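\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openprob}[theorem]{Open Problems}

\begin{document}

\title[Conditional regularity: renormalised solutions]{Conditional regularity of the non-cutoff Boltzmann equation: renormalised solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that renormalised solutions of the non-cutoff Boltzmann equation on the three-dimensional torus are smooth for positive times, provided that their mass, energy and entropy densities are bounded and that they stay away from vacuum. The result covers hard potentials, and moderately soft potentials for data with finite moments. In particular, the defect measure of Alexandre and Villani vanishes. The conditional regularity theorem of Imbert and Silvestre gives such a conclusion as an a priori estimate on classical solutions.

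We first show that the cross terms between an upper level set and its complement dominate the reaction term. Together with the conservation of mass, this allows for a De Giorgi argument in $L^1$, which makes the solution bounded. We then generate decay in velocity, and we prove that decaying H\"older continuous distributional solutions are smooth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem formulation}
We study the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\qquad t\in(0,T),\ x\in\T^3,\ v\in\R^3,
\end{equation}
with $T<\infty$ and with the collision operator
\[
Q(g,h)(v)=\int_{\R^3}\int_{\mathbb S^2}(g'_*h'-g_*h)\,B\dd\sigma\dd v_*,\qquad B=|v-v_*|^\gamma\, b(\cos\theta).
\]
Here $h'=h(v')$, $g_*=g(v_*)$, $g'_*=g(v'_*)$, and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=v+v_*-v',\qquad \cos\theta=\sigma\cdot\frac{v-v_*}{|v-v_*|}.
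\]
As usual, $b$ is symmetrised so that it vanishes for $\theta>\frac\pi2$. We assume that it is smooth for $\theta\in(0,\frac\pi2]$ and that, in this range,
\begin{equation}\label{eq:kernel}
b(\cos\theta)\approx\theta^{-2-2s},\qquad\text{where}\quad s\in(0,1),\quad\gamma\le1,\quad 0\le\gamma+2s\le2 .
\end{equation}
We say that $g:\R^3\to[0,\infty)$ satisfies the \emph{hydrodynamic bounds} if
\begin{equation}\label{eq:H}
0<m_0\le\int g\dd v\le M_0,\qquad\int g\,|v|^2\dd v\le E_0,\qquad\int g\log g\dd v\le H_0 .
\end{equation}
A function $f(t,x,v)$ satisfies \eqref{eq:H} if $f(t,x,\cdot)$ does for almost every $(t,x)$.

There are two main theories for large solutions of \eqref{eq:B}. Alexandre and Villani \cite{AV} construct global solutions for data of finite mass, energy and entropy. These \emph{renormalised solutions with defect measure} satisfy the equation only as an inequality for concave functions of $f$. Imbert and Silvestre \cite{ISglobal} show that \eqref{eq:H} controls all derivatives of a solution, \emph{provided that the solution is classical}. Whether the second theory applies to weak solutions is one of the questions left open in \cite{ISsurvey}.

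It cannot be answered by passing to the limit in the a priori estimates. The bounds \eqref{eq:H} are known for the given solution only, and not for a sequence of approximations. Nor is there a uniqueness theorem that identifies a renormalised solution with a better one.

\subsection{Main results}
We answer the question for renormalised solutions.

\begin{theorem}[Smoothness of renormalised solutions]\label{thm:main}
Assume \eqref{eq:kernel}. Let $f$ be a renormalised solution of \eqref{eq:B} in the sense of Definition \ref{def:sol}, which satisfies \eqref{eq:H} and the energy inequality
\begin{equation}\label{eq:energy}
\iint f(t)\,|v|^2\dd v\dd x\le\iint f(0)\,|v|^2\dd v\dd x,\qquad 0\le t<T.
\end{equation}
If $\gamma\le0$, assume also that $\iint f(0)\vv^k\dd v\dd x<\infty$ for every $k$.

Then $f\in C^\infty((0,T)\times\T^3\times\R^3)$, it solves \eqref{eq:B} classically, and its defect measures vanish. For all $\tau\in(0,T)$, $q\ge0$ and every derivative $\partial$ in $(t,x,v)$, of any order,
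\begin{equation}\label{eq:main}
\sup_{[\tau,T)\times\T^3\times\R^3}\vv^q\,|\partial f|\le C .
\end{equation}
The constant depends only on $\tau,T,q,\partial,B$, on the constants in \eqref{eq:H} and, if $\gamma\le0$, on the moments of $f(0)$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The solutions constructed in \cite{AV} satisfy \eqref{eq:energy}. This is the usual condition that excludes solutions with increasing energy, such as those of \cite{LW}. We do not use the entropy inequality.
\item The range of $\gamma+2s$ is the one of \cite{ISglobal}, endpoints included. For $\gamma\le0$ we ask for integral moments of the datum, where \cite{ISglobal} asks for pointwise decay.
\item It follows that $f$ satisfies the local conservation laws of mass, momentum and energy, and that the results on classical solutions under \eqref{eq:H} apply to $f$ on $[\tau,T)$.
\item As in \cite{ISglobal}, the bounds \eqref{eq:H} are an assumption. We do not prove them.
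\end{enumerate}
\end{remark}

\subsection{Contribution}
To our knowledge, Theorem \ref{thm:main} is the first result that derives smoothness of a renormalised solution from macroscopic information alone. It says that a non-zero defect measure, like a singularity, can only occur if one of the bounds \eqref{eq:H} fails.

Two gaps have to be closed. The first lies between the renormalised formulation and the energy class. A renormalised solution is a \emph{super}-solution which is not known to be square integrable, whereas upper bounds are normally proved for \emph{sub}-solutions in $L^2_{t,x}H^s_v$.

\begin{proposition}[$L^1$-$L^\infty$ bound]\label{prop:bounded}
Assume \eqref{eq:kernel}, and let $f$ be a renormalised solution which satisfies \eqref{eq:H}. Then
\[
f(t,x,v)\le C\big(1+t^{-\frac3{2s}}\big)\quad\text{almost everywhere},
\]
with $C$ depending only on $B$ and on the constants in \eqref{eq:H}. Moreover, $f$ solves \eqref{eq:B} in the sense of distributions, and $f\in L^2_{loc}((0,T)\times\T^3;H^s_{loc}(\R^3))$.
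\end{proposition}

The second gap lies between the energy class and classical solutions. The decay estimates \cite{IMS} and the Schauder estimates \cite{ISschauder} behind \cite{ISglobal} are a priori estimates. We replace them by Proposition \ref{prop:moments} and Theorem \ref{thm:bootstrap}, which hold for distributional solutions.

\subsection{Literature}

\subsubsection{On weak solutions}
Renormalised solutions go back to DiPerna and Lions \cite{DL} in the cutoff case. Without cutoff, Ars\'enio and Masmoudi \cite{AM} obtain a small fractional regularity for renormalisations of $f$. For spatially homogeneous solutions, smoothing of weak solutions is known \cite{AMUXY,CH}. For hard spheres, where there is no smoothing, a recent preprint \cite{OAI} constructs two entropy solutions with the same datum.

\subsubsection{On conditional regularity}
The $L^\infty$ bound for classical solutions is due to Silvestre \cite{Sil}, by a maximum principle. Fern\'andez-Real, Ros-Oton and Weidner \cite{FRW} vary the macroscopic assumptions of \cite{ISglobal}. For soft potentials, Henderson, Snelson and Tarfulea \cite{HST} construct classical solutions from bounded, decaying data.

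The works closest to ours are those of Ouyang and Silvestre \cite{OS} and of Imbert and Loher \cite{IL}. They prove pointwise bounds under \eqref{eq:H} for certain classes of weak solutions in bounded domains. Their starting point is a sub-solution property for convex truncations of $f$, which is either postulated or derived from assumed regularity, and they do not address smoothness. The use of such truncations for the Boltzmann equation appears in \cite{GIS} as well.

\subsubsection{On level sets and tails}
Kassmann and Weidner \cite{KWpar} control the tail of a non-local parabolic equation in $L^1$ by testing with a negative power of the solution. For kinetic equations, tail terms cannot in general be removed from local estimates \cite{KWfail}; see \cite{APP} for estimates that keep them.

Our argument is inspired by Loher \cite{Loh}. She considers solutions that conserve mass and solve the equation for all velocities. She applies the super-solution property to a concave function of a level set, exploits the sign of the \emph{cross terms}, in which the two velocities lie on opposite sides of the level, and performs De Giorgi's argument in $L^1$. We borrow this mechanism, but none of the statements of \cite{Loh}.

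\begin{openprob}
\begin{enumerate}
\item Does Theorem \ref{thm:main} hold for distributional solutions that are not assumed to be renormalised?
\item Are renormalised solutions which satisfy \eqref{eq:H} and \eqref{eq:energy} determined by their initial datum? Our result concerns positive times and does not decide this.
\end{enumerate}
\end{openprob}

\subsection{Strategy}

\subsubsection{For the boundedness}
The ingredients of \cite{Loh} are precisely what a renormalised solution provides: concave inequalities, valid for all velocities, and the conservation of mass. Since $(f-l)_+=f-\min\{f,l\}$, a lower bound on the growth of $\iint\min\{f,l\}$ is an upper bound on the growth of $\iint(f-l)_+$. For this renormalisation the dissipation consists of cross terms only. Under \eqref{eq:H} they are coercive, by an argument that goes back to \cite{Sil}. We obtain a transport inequality in time and in the level $l$, which takes the place of De Giorgi's iteration. No $L^2$ norm enters.

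\subsubsection{For the smoothness}
Once $f$ is bounded it lies in the energy class, and the H\"older estimate of \cite{IS} applies. A truncated Povzner inequality, in the spirit of \cite{MW}, gives all moments. Interpolation then yields pointwise decay; moments are used to this end in \cite{CS} too. Finally, we localise in frequency at almost the kinetic scale. A paraproduct decomposition \cite{Bony} shows that each block solves a linear equation up to errors that are small thanks to the H\"older bound. The energy estimate and a hypoelliptic transfer of regularity as in \cite{Bou} improve the regularity by a fixed amount, and we iterate.

\subsection{Notation}
We set $\mathcal T=\partial_t+v\cdot\nabla_x$, $\vv=(1+|v|^2)^{1/2}$ and $z=v-v_*$. The torus has volume one, and $\chi_E$ is the indicator function of $E$. The spaces $L^p_q$ and $H^k_q$ refer to the velocity variable, with norms $\norm{\vv^qh}_{L^p}$ and $\norm{\vv^qh}_{H^k}$. Implicit constants may always depend on $B$ and on the constants in \eqref{eq:H}. We fix a radially non-increasing $\phi\in C_c^\infty(B_2)$ with $\phi=1$ in $B_1$, and write $\phi_R=\phi(\cdot/R)$.

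\subsection{Outline}
Section \ref{sec:prelim} contains the notion of solutions and the results that we quote. Section \ref{sec:cross} estimates the cross terms, and Section \ref{sec:DG} proves Proposition \ref{prop:bounded}. The decay is derived in Section \ref{sec:decay}. Section \ref{sec:smooth} establishes higher regularity and Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The collision operator}
As a distribution, $Q$ is given by
\[
\langle Q(g,h),\varphi\rangle=\iint g_*h\,\mathcal A\varphi\dd v_*\dd v,\qquad\mathcal A\varphi=\int_{\mathbb S^2}(\varphi'-\varphi)B\dd\sigma,
\]
where one integrates over the azimuth of $\sigma$ first. We have $|v'-v|=|z|\sin\frac\theta2$, and the azimuthal mean of $v'-v$ is $-z\sin^2\frac\theta2$. Taylor's formula and \eqref{eq:kernel} thus give, for $R\ge1$,
\[
|\mathcal A\phi_R|\lesssim|z|^\gamma\int_0^{\pi/2}\min\Big\{1,\theta^2\Big(\frac{|z|}R+\frac{|z|^2}{R^2}\Big)\Big\}\frac{\dd\theta}{\theta^{1+2s}}\lesssim R^{-s}\big(|z|^{-1}+|z|^2\big).
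\]
The same bound with $R=1$ holds for any test function. If $g$ satisfies \eqref{eq:H}, it follows that
\begin{equation}\label{eq:cutoff}
|\langle Q(g,h),\phi_R\rangle|\lesssim R^{-s}\big(\norm h_{L^1_2}+\norm h_{L^2}\big).
\end{equation}

The cancellation lemma \cite{ADVW} states that, for a constant $c_b>0$,
\[
\mathcal S_g:=\iint(g'_*-g_*)B\dd\sigma\dd v_*=c_b\,g*|\cdot|^\gamma .
\]
By Carleman's representation, see \cite{Sil}, there holds $\iint g'_*F(v')B\dd\sigma\dd v_*=\int F(v')K_g(v,v')\dd v'$ for $g,F\ge0$, with a kernel that satisfies
\begin{equation}\label{eq:carleman}
K_g(v,v+h)\approx|h|^{-3-2s}\int_{\{w\perp h,\ |w|\ge|h|\}}g(v+w)\,|w|^{\gamma+2s+1}\dd w .
\end{equation}
The restriction $|w|\ge|h|$ corresponds to $\theta\le\frac\pi2$. For Schwartz functions $w$ we have
\begin{equation}\label{eq:dirichlet}
\langle Q(g,w),w\rangle=-\frac12\mathcal D_g(w)+\frac12\int\mathcal S_g\,w^2\dd v,\qquad\mathcal D_g(w):=\iint(w'-w)^2K_g\dd v'\dd v .
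\end{equation}
We use the following known estimates, in a form weaker than the original one.

\begin{theorem}[Coercivity and upper bounds]\label{thm:known}
Assume \eqref{eq:kernel}.
\begin{enumerate}
\item {\rm(\cite{ADVW} for the local form; \cite[Section 2]{AMUXY} and \cite{He} for the weighted form.)} Let $g$ satisfy \eqref{eq:H}. Then
\begin{align}
\norm w^2_{H^s(B_R)}&\le C_R\big(\mathcal D_g(w)+\norm w^2_{L^2_1}\big)&&\text{for }w\in L^2_1,\ R>0,\label{eq:coer-loc}\\
\norm w^2_{H^s_{-1}}&\lesssim\mathcal D_g(w)+\norm w^2_{L^2_1}&&\text{for Schwartz functions }w.\label{eq:coer}
\end{align}
\item {\rm(\cite[Theorem 1.1]{He}.)} For every $q\ge0$ there is $N$ such that, for $g,h$ of any sign,
\begin{align}
\norm{Q(g,h)}_{L^2_q}&\lesssim\norm g_{L^2_N}\norm h_{H^{2s}_N},\label{eq:Q1}\\
\norm{Q(g,h)}_{H^{-2s}}&\lesssim\norm g_{L^2_N}\norm h_{L^2_N}.\label{eq:Q2}
\end{align}
\end{enumerate}
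\end{theorem}

\subsection{Renormalised solutions}
For a concave function $\beta$ we set
\[
\Gamma_\beta(a,a')=\beta(a)+\beta'(a)(a'-a)-\beta(a')\ge0 .
\]

\begin{definition}[Notion of solutions, \cite{AV}]\label{def:sol}
Let $f\in C([0,T);\mathcal D'(\T^3\times\R^3))$ be non-negative, with $\vv^2f(t)$ bounded in $L^1(\T^3\times\R^3)$. It is a \emph{renormalised solution} of \eqref{eq:B} if
\begin{enumerate}
\item the mass $\iint f(t)\dd v\dd x$ is independent of $t\in[0,T)$;
\item for all $\beta\in C^2([0,\infty))$ with $\beta(0)=0$, $0<\beta'(a)\le\frac{C_\beta}{1+a}$ and $\beta''<0$,
\begin{equation}\label{eq:renorm}
\mathcal T\beta(f)\ge Q(f,\beta(f))-\big(\beta(f)-f\beta'(f)\big)\mathcal S_f+\int\Gamma_\beta(f,f')\,K_f\dd v'
\end{equation}
in the sense of distributions.
\end{enumerate}
The right-hand side is the meaning given to $\beta'(f)Q(f,f)$. The difference of the two sides is the \emph{defect measure}.
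\end{definition}

For a level $l>0$ we define the cross terms and the reaction term by
\begin{align*}
\mathcal C_l(g)&=\iint\big[\chi_{g>l}\,(l-g')_++\chi_{g\le l}\,(g'-l)_+\big]K_g(v,v')\dd v'\dd v,\\
\mathcal R_l(g)&=l\int_{\{g>l\}}\mathcal S_g\dd v .
\end{align*}

\begin{lemma}\label{lem:concave}
Let $f$ be a renormalised solution which satisfies \eqref{eq:H}. Let $0\le\omega\in C_c([0,\infty))$ and $\beta(a)=\int_0^\infty\min\{a,l\}\,\omega(l)\dd l$. Then \eqref{eq:renorm} holds for $\beta$, and in $\mathcal D'(0,T)$
\begin{equation}\label{eq:integrated}
\frac{\rm d}{{\rm d}t}\iint\beta(f)\dd v\dd x\ge\int_0^\infty\omega(l)\int_{\T^3}\big(\mathcal C_l(f)-\mathcal R_l(f)\big)\dd x\dd l .
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ be $\beta(f)$ or $\log(1+f)$. Then $h\lesssim\min\{f,f^{1/3}\}$, so $h$ is bounded in $L^1_2\cap L^3$ uniformly in $(t,x)$. As $-2<\gamma\le1$, the integral $\int h\,\mathcal S_f\dd v$ is bounded too. Hence the first two terms on the right of \eqref{eq:renorm} are finite for both nonlinearities.

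Since $\beta''=-\omega$, the function $\beta+\delta\log(1+\cdot)$ is admissible for $\delta>0$. The inequality \eqref{eq:renorm} is linear in the nonlinearity. We drop the non-negative $\Gamma$-term of the logarithm and let $\delta\to0$. This gives \eqref{eq:renorm} for $\beta$.

We now test with $\zeta(t)\phi_R(v)$, where $\zeta\ge0$, and let $R\to\infty$. The term $Q(f,\beta(f))$ disappears by \eqref{eq:cutoff}. The $\Gamma$-term converges monotonically, and the others by dominated convergence. It remains to note that
\begin{align*}
\beta(a)-a\beta'(a)&=\int l\,\chi_{a>l}\,\omega(l)\dd l,\\
\Gamma_\beta(a,a')&=\int\big[\chi_{a>l}(l-a')_++\chi_{a\le l}(a'-l)_+\big]\omega(l)\dd l.\qedhere
\end{align*}
\end{proof}

\subsection{H\"older estimate}
The next statement combines two results of Imbert and Silvestre.

\begin{theorem}[H\"older estimate, \cite{IS,ISglobal}]\label{thm:holder}
Let $f\ge0$ be a bounded distributional solution of \eqref{eq:B} in $(\frac\tau2,T)\times\T^3\times\R^3$. Assume that it satisfies \eqref{eq:H} and belongs to $L^2_{loc}((\frac\tau2,T)\times\T^3;H^s_{loc})$. Then $f$ is continuous, and for $t\in[\tau,T)$
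\begin{equation}\label{eq:holder}
|f(t,x,v)-f(t,\bar x,\bar v)|\le C\vv^3\big(|x-\bar x|+|v-\bar v|\big)^{\alpha_0},
\end{equation}
where $\alpha_0\in(0,1)$ and $C$ depend only on $B$, \eqref{eq:H}, $\tau$ and $\norm f_{L^\infty}$.
\end{theorem}

\begin{proof}
The first result is \cite[Theorem 1.5]{IS}, restated as \cite[Theorem 4.2]{ISglobal}. It concerns equations $\mathcal Tf=\mathcal L_Kf+h$, with $\mathcal L_Kf={\rm PV}\int(f'-f)K\dd v'$, whose kernel satisfies the non-degeneracy, boundedness and cancellation conditions listed there. A weak solution in the kinetic cylinder $Q_1$, bounded on $(-1,0]\times B_1\times\R^3$, satisfies
\[
\norm f_{C^{\alpha_0}(Q_{1/2})}\lesssim\norm f_{L^\infty}+\norm h_{L^\infty(Q_1)} .
\]
Weak solutions are required to lie locally in $C_tL^2_{x,v}\cap L^2_{t,x}H^s_v$, with $\mathcal Tf$ locally in $L^2_{t,x}H^{-s}_v$.

The second result is in \cite[Section 5]{ISglobal}. For $|v_0|\ge2$, let $T_0$ divide the component along $v_0$ by $|v_0|$ and fix $v_0^\perp$. Consider the change of variables
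\[
(t,x,v)\mapsto\big(t_0+|v_0|^{-\gamma-2s}t,\ x_0+|v_0|^{-\gamma-2s}(T_0x+tv_0),\ v_0+T_0v\big),
\]
and a Galilean translation if $|v_0|<2$. In the new variables the Boltzmann kernel satisfies the above conditions, with constants that depend only on $B$, on \eqref{eq:H} and, if $\gamma<0$, on $\sup\mathcal S_f$. This concerns the kernel at fixed $(t,x)$ and involves no regularity of $f$.

We check that $f$ is a weak solution. The distribution $Q(f,f)$ depends only on $b(\cos\theta)+b(-\cos\theta)$, so in this proof we may use the normalisation of $b$ from \cite{IS}. The bilinear form of $\mathcal L_{K_f}$ is locally bounded on $H^s$ by \cite[Theorem 4.1]{IS}. Therefore the identity $Q(f,h)=\mathcal L_{K_f}h+\mathcal S_fh$ extends from smooth $h$ to $h=f$, and $\mathcal Tf$ is locally in $L^2_{t,x}H^{-s}_v$. Continuity in time with values in $L^2_{loc}$ follows in the standard way, by mollifying $\phi_Rf$ in $(t,x)$.

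Since $\mathcal S_ff\lesssim\vv^{\max\{\gamma,0\}}$, the source is bounded in the new variables. We apply the first result in a cylinder whose radius depends on $\tau$. At fixed time, the inverse of the change of variables has Lipschitz constant $\lesssim\langle v_0\rangle^3$. This yields \eqref{eq:holder} at distances below $c\vv^{-3}$. At larger distances it follows from the boundedness of $f$.
\end{proof}

\section{Cross terms on upper level sets}\label{sec:cross}

In this section time and space are frozen. The upper level set $\{g>l\}$ is small, so each of its points interacts strongly with the lower level set. We need this in both directions, because the kernel is not symmetric.

\begin{proposition}[Coercivity of the cross terms]\label{prop:cross}
There are $l_0\ge2$ and $c_1>0$ such that, for every $g$ satisfying \eqref{eq:H} and every $l\ge l_0$,
\[
\mathcal C_l(g)-\mathcal R_l(g)\ge c_1\,l^{\frac{2s}3}\int_{\{g>l\}}g\dd v .
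\]
\end{proposition}

\begin{proof}
Recall that \eqref{eq:H} implies $\int g\log_+g\dd v\le H_1$ for some constant $H_1$.

\textit{Step 1: Interaction with the lower level set.}
Fix $v$, and set $K_0(h)=K_g(v,v+h)$ and $K_1(h)=K_g(v+h,v)$. We claim that, for $l$ large and $j\in\{0,1\}$,
\begin{equation}\label{eq:visible}
\int\chi_{g(v+h)\le l/2}\,K_j(h)\dd h\gtrsim l^{\frac{2s}3}\vv^{\gamma+2s}.
\end{equation}
By the energy bound, some ball $B_{R_0}$ carries a mass of at least $m_0/2$. By the entropy bound, the parts of this ball where $g$ is very small or very large carry at most $m_0/4$. So there is $c_0>0$ such that $G=\{u\in B_{R_0}:g(u)\ge c_0\}$ has measure at least $c_0$.

Fix $r_0\le\frac12$ with $|B_{2r_0}|\le c_0/2$, and let $G_v=G\setminus B_{2r_0}(v)$. Then $|G_v|\ge c_0/2$, and $|u-v|\approx\vv$ on $G_v$. For $|h|\le r_0$, let $\Sigma_j(h)\le\pi R_0^2$ be the area of the section of $G_v$ by the plane $v+jh+h^\perp$. For $u$ in this section, $w=u-v-jh$ satisfies $|w|\ge|u-v|/2\ge|h|$. Thus \eqref{eq:carleman} gives
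\[
K_j(h)\gtrsim\vv^{\gamma+2s+1}|h|^{-3-2s}\,\Sigma_j(h).
\]
The map $e\mapsto e\cdot(u-v)$ sends the surface measure of $\mathbb S^2$ to the constant density $2\pi/|u-v|$ on $(-|u-v|,|u-v|)$. Hence, for $0<\rho\le r_0$,
\[
\int_{\mathbb S^2}\Sigma_j(\rho e)\dd e=2\pi\int_{G_v}\frac{\dd u}{|u-v|}\gtrsim\vv^{-1}.
\]
On the other hand, $|\{g>l/2\}\cap B_{r_0}(v)|\lesssim l^{-1}\vv^{-2}$ by Chebyshev's inequality. For any $r\le r_0$, the left-hand side of \eqref{eq:visible} is therefore at least a constant times
\[
\vv^{\gamma+2s+1}r^{-3-2s}\big(c\,r^3\vv^{-1}-C\,l^{-1}\vv^{-2}\big).
\]
We choose $r^3=2C/(c\,l\vv)$, which is admissible for $l$ large. The last expression is then comparable to $\vv^{\gamma+2s}r^{-2s}$, and \eqref{eq:visible} follows.

\textit{Step 2: The cross terms.}
We apply \eqref{eq:visible} with $j=0$ to the first term of $\mathcal C_l$. In the second term we exchange the names of $v$ and $v'$ and use $j=1$. This gives
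\begin{equation}\label{eq:cross-lower}
\mathcal C_l(g)\gtrsim l^{\frac{2s}3}\int_{\{g>l\}}\Big(\frac l2+(g-l)\Big)\vv^{\gamma+2s}\dd v\gtrsim l^{\frac{2s}3}\int_{\{g>l\}}g\,\vv^{\gamma+2s}\dd v .
\end{equation}

\textit{Step 3: The reaction term.}
If $\gamma\ge0$, then $\mathcal S_g\lesssim\vv^\gamma$, and so $\mathcal R_l(g)\lesssim\int_{\{g>l\}}g\vv^\gamma\dd v$.

If $\gamma<0$, let $p=-\gamma/3\in(0,\frac{2s}3]$. We use the elementary bound
\[
\norm{h*|\cdot|^\gamma}_{L^\infty}\lesssim\norm h_{L^1}^{1-p}\norm h_{L^\infty}^p .
\]
Split $g=g_1+g_2+g_3$, according to whether $g\le\sqrt l$, $\sqrt l<g\le l$ or $g>l$. The entropy bound gives $\norm{g_2}_{L^1}\lesssim1/\log l$ and $|\{g>l\}|\lesssim1/(l\log l)$. Hence
\[
(g_1+g_2)*|\cdot|^\gamma\lesssim l^{\frac p2}+l^p(\log l)^{p-1},\qquad\chi_{g>l}*|\cdot|^\gamma\lesssim(l\log l)^{p-1}.
\]
We use the first bound together with $l\,|\{g>l\}|\le\int_{\{g>l\}}g$. For the contribution of $g_3$ we use the second bound and Fubini's theorem. We obtain
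\[
\mathcal R_l(g)\lesssim\big(l^{\frac p2}+l^p(\log l)^{p-1}\big)\int_{\{g>l\}}g\dd v .
\]
The prefactor is $o(l^{2s/3})$, since $p\le\frac{2s}3<1$. As $\gamma+2s\ge0$, in both cases $\mathcal R_l(g)$ is at most half of the lower bound in \eqref{eq:cross-lower} when $l$ is large.
\end{proof}

\section{Boundedness from level sets in $L^1$}\label{sec:DG}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
Our control quantity is
\[
A(t,l)=\iint(f(t)-l)_+\dd v\dd x .
\]
It is Lipschitz in $l\ge l_0$, with $\partial_lA=-|\{f(t)>l\}|$. Moreover $A(t,l)\le H_1/\log l$ for almost every $t$.

\textit{Step 1: A transport inequality in time and level.}
We apply Lemma \ref{lem:concave} with $\omega$ supported in $(l_0,\infty)$. By the conservation of mass, the left-hand side of \eqref{eq:integrated} equals $-\frac{\rm d}{{\rm d}t}\int A\,\omega\dd l$. Proposition \ref{prop:cross} bounds the right-hand side from below. Any non-negative test function of $(t,l)$ is a limit of sums of products $\zeta(t)\omega(l)$ with non-negative factors. Therefore
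\[
\partial_tA\le-c_1\,l^{1+\frac{2s}3}|\{f(t)>l\}|=c_1\,l^{1+\frac{2s}3}\,\partial_lA\qquad\text{in }\mathcal D'\big((0,T)\times(l_0,\infty)\big).
\]

\textit{Step 2: The upper bound.}
Let $\varsigma=\frac3{2sc_1}l^{-2s/3}$, and let $\varsigma_0$ correspond to $l_0$. In this variable the inequality reads $(\partial_t+\partial_\varsigma)A\le0$. So for almost every $t_0\in(0,T)$, the non-negative function $\varsigma\mapsto A(t_0+\varsigma,l(\varsigma))$ agrees almost everywhere with a non-increasing one. It is bounded by $H_1/\log l(\varsigma)$, which tends to zero as $\varsigma\to0$. Hence $A=0$ almost everywhere in $\{\varsigma<\min\{t,\varsigma_0\}\}$. This means that
\[
f\le\max\Big\{l_0,\Big(\frac3{2sc_1t}\Big)^{\frac3{2s}}\Big\}\qquad\text{almost everywhere}.
\]

\textit{Step 3: The equation.}
Fix $\tau>0$, and let $L$ be a bound for $f$ on $(\tau,T)$. Take $\omega$ supported in $(L,\infty)$ with integral one, so that $\beta(a)=a$ on $[0,L]$. Then \eqref{eq:renorm} says that $\nu=\mathcal Tf-Q(f,f)$ is a non-negative measure on $(\tau,T)\times\T^3\times\R^3$. For $0\le\zeta\in C_c^\infty(\tau,T)$,
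\[
\int\zeta\phi_R\dd\nu=-\int\zeta'\iint f\phi_R\dd v\dd x\dd t-\iint\zeta\,\langle Q(f,f),\phi_R\rangle\dd x\dd t .
\]
As $R\to\infty$, the first term tends to zero by the conservation of mass, and the second by \eqref{eq:cutoff}. Thus $\nu=0$.

\textit{Step 4: The energy class.}
Now take $\omega=1$ on $[0,L]$. Then $\Gamma_\beta(f,f')=\frac12(f'-f)^2$ on $(\tau,T)$, that is, $\int\omega\,\mathcal C_l(f)\dd l=\frac12\mathcal D_f(f)$. The quantities $\int\omega\,\mathcal R_l(f)\dd l$ and $\iint\beta(f)$ are bounded. So \eqref{eq:integrated} shows that $\mathcal D_f(f)$ is locally integrable in $(t,x)$, and we conclude with \eqref{eq:coer-loc}.
\end{proof}

\section{Decay in velocity}\label{sec:decay}

\subsection{Moments}
We write $\mathcal M_k(t)=\iint f(t)\vv^k\dd v\dd x$. At first only $\mathcal M_2$ is known to be finite. We proceed as in Section \ref{sec:DG}: we test with a bounded concave function, now of $|v|^2$, and subtract the result from a conserved quantity.

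\begin{proposition}[Moment bounds]\label{prop:moments}
Under the assumptions of Theorem \ref{thm:main}, the energy is constant on $[0,T)$. Moreover, $\sup_{[\tau,T)}\mathcal M_k<\infty$ for all $\tau>0$ and $k\ge0$.
\end{proposition}

\begin{proof}
Fix a smooth convex $\psi$ with $\psi=0$ on $[0,1]$ and $\psi(r)=r-\frac32$ for $r\ge2$. For $R>0$ set $\psi_R=R\psi(\cdot/R)$ and
\[
u_R(t)=\iint f\,\psi_R(|v|^2)\dd v\dd x,\qquad e_R(t)=\iint_{\{|v|^2\ge R\}}f\,|v|^2\dd v\dd x .
\]
Then $\frac12e_{3R}\le u_R\le e_R$. From now on $R\ge R_1:=\max\{1,2E_0/m_0\}$.

\textit{Step 1: A truncated Povzner inequality.}
Let $r=|v|^2\ge r_*=|v_*|^2$. Write $\sigma=\cos\theta\,z/|z|+\sin\theta\,n$, with a unit vector $n\perp z$. Then $|v'|^2=Y+Z$ and $|v'_*|^2=Y_*-Z$, where
\[
Y=r\cos^2\tfrac\theta2+r_*\sin^2\tfrac\theta2,\qquad Y_*=r+r_*-Y,\qquad Z=|z|\sin\theta\;v_*\cdot n .
\]
The azimuthal mean of $Z$ is zero. Replacing $n$ by $-n$ shows that $|Z|\le\min\{Y,Y_*\}$. Since $|z||v_*\cdot n|\le|v\times v_*|$, we also have
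\[
Z^2\le\theta^2|z|^2r_*,\qquad Z^2\le rr_*\sin^2\theta\le4r_*\min\{Y,Y_*\}.
\]
Now $\psi_R''\lesssim R^{-1}\chi_{[R,2R]}$, and $(1-\mu)Y\le Y+\mu Z\le2r$ for $\mu\in[0,1]$. Thus the remainder in Taylor's formula satisfies
\[
Z^2\int_0^1(1-\mu)\psi_R''(Y+\mu Z)\dd\mu\lesssim\frac{Z^2\chi_{r\ge R/2}}{\max\{R,Y\}}\lesssim r_*\min\Big\{1,\frac{\theta^2|z|^2}R\Big\}\chi_{r\ge R/2}.
\]
The same holds for $(Y_*,-Z)$. Integrated against $B\dd\sigma$, the right-hand side is at most a constant times $R^{-s}r_*|z|^{\gamma+2s}\chi_{r\ge R/2}$. By \eqref{eq:kernel}, $|z|^{\gamma+2s}\lesssim r$ on this set. Writing $\Delta\psi_R=\psi_R(|v'|^2)+\psi_R(|v_*'|^2)-\psi_R(r)-\psi_R(r_*)$, we obtain
\[
\int\Delta\psi_R\,B\dd\sigma\le-\int\mathcal G\,B\dd\sigma+CR^{-s}\,r\,r_*\,\chi_{r\ge R/2},
\]
where $\mathcal G=\psi_R(r)+\psi_R(r_*)-\psi_R(Y)-\psi_R(Y_*)$ is non-negative by convexity.

Suppose that $r_*\le R$, $8R\le r\le16R$ and $\theta\in[\frac\pi3,\frac\pi2]$. Then $Y,Y_*\ge2R$, so $\mathcal G=\frac32R-r_*\ge\frac R2$. For such $r,r_*$ we have $|z|\approx\sqrt R$, and therefore $\int\mathcal GB\dd\sigma\gtrsim R^{1+\gamma/2}$.

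\textit{Step 2: Conservation of energy.}
Up to a constant, $|v|^2-\psi_R(|v|^2)$ is a test function. By Proposition \ref{prop:bounded} we may use it in \eqref{eq:B}. We symmetrise in $(v,v_*)$ and apply Step 1. By \eqref{eq:H}, $\int f_*r_*\dd v_*\le E_0$ and $\int_{\{r_*\le R\}}f_*\dd v_*\ge m_0/2$ for almost every $(t,x)$. Hence
\begin{equation}\label{eq:povzner}
\frac{\rm d}{{\rm d}t}\iint f\,\big(|v|^2-\psi_R(|v|^2)\big)\dd v\dd x\ge cR^{\frac\gamma2}(e_{8R}-e_{16R})-CR^{-s}e_{R/2}.
\end{equation}
The integral on the left is continuous on $[0,T)$. We integrate in time and let $R\to\infty$. This shows that the energy is non-decreasing. By \eqref{eq:energy} it is constant.

\textit{Step 3: Summation.}
By Step 2, the left-hand side of \eqref{eq:povzner} is $-u_R'$. For $p\ne0$, we multiply by $R^p$ and sum over $R=2^jR_1$, $0\le j\le J$. With $U_J=\sum R^pu_R$, and since $e_{R/2}\le2u_{R/8}$, we find
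\[
U_J'+c\sum R^{p+\frac\gamma2}(e_{8R}-e_{16R})\le C_p(1+U_J).
\]
We apply Gronwall's lemma and let $J\to\infty$. If $p>0$, then $1+U_\infty\approx\mathcal M_{2+2p}$. So for every $t_1\in[0,T)$,
\begin{equation}\label{eq:propagate}
\sup_{[t_1,T)}\mathcal M_{2+2p}+\int_{t_1}^T\mathcal M_{2+2p+\gamma}\dd t\le C_{p,T}\,\mathcal M_{2+2p}(t_1).
\end{equation}
With $t_1=0$ this settles the case $\gamma\le0$.

If $\gamma>0$, we first take $p=-\gamma/4$. Then $U_\infty$ is bounded by a multiple of the energy, and we obtain $\int_0^T\mathcal M_{2+\gamma/2}\dd t\le C_T$. By Chebyshev's inequality, $\mathcal M_{2+\gamma/2}$ is controlled at some time in any given interval. Each application of \eqref{eq:propagate}, followed by Chebyshev's inequality, then raises the order by $\gamma$ within an arbitrarily short time.
\end{proof}

\subsection{Pointwise decay}
For $y\in\R^6$ we denote by $h^y$ the translate of $h$ by $y$ in the variables $(x,v)$.

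\begin{lemma}\label{lem:decay}
Under the assumptions of Theorem \ref{thm:main}, let $\tau_0\in(0,T)$. There is $\alpha\in(0,s]$ such that, for all $q\ge0$ and $y\in\R^6$,
\begin{equation}\label{eq:weighted}
\vv^qf\le C_q,\qquad\vv^q|f^y-f|\le C_q|y|^\alpha\langle y\rangle^q\qquad\text{on }[\tau_0,T)\times\T^3\times\R^3 .
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:bounded}, Theorem \ref{thm:holder} applies. Let $\mu=f(t,x,v)>0$. By \eqref{eq:holder}, $f(t)\ge\mu/2$ on the ball of radius $\rho=c(\mu\vv^{-3})^{1/\alpha_0}\le\frac12$ around $(x,v)$. Hence $\mu\rho^6\vv^k\lesssim\mathcal M_k(t)$ for every $k$. With Proposition \ref{prop:moments} this proves the first bound.

For $|y|\ge1$ the second bound follows from the first. For $|y|\le1$ we take the geometric mean of \eqref{eq:holder} and the first bound, and set $\alpha=\min\{s,\alpha_0/2\}$.
\end{proof}

\section{Higher regularity}\label{sec:smooth}

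\begin{theorem}[H\"older solutions are smooth]\label{thm:bootstrap}
Assume \eqref{eq:kernel}. Let $f\ge0$ be a distributional solution of \eqref{eq:B} on $(\tau_0,T)$ which satisfies \eqref{eq:H} and \eqref{eq:weighted}. Then $f$ is smooth, and \eqref{eq:main} holds for every $\tau>\tau_0$.
\end{theorem}

\subsection{Frequency decomposition}
We set
\[
\varepsilon=\frac\alpha2,\qquad a=1+2s-\varepsilon>1,\qquad\kappa=\varepsilon\,\frac{1-s}{1+s}.
\]
The kinetic scaling corresponds to $a=1+2s$. The smaller value makes the commutator with the transport operator a term of lower order.

Let $(\eta,\xi)$ be the Fourier variables of $(x,v)$. The gauge $[\eta,\xi]=\max\{|\eta|^{1/a},|\xi|\}$ satisfies the triangle inequality. For dyadic $\lambda\ge1$, let $S_\lambda$ be the multiplier with symbol $\phi(\eta/\lambda^a)\phi(\xi/\lambda)$. Let $P_1=S_1$, and $P_\lambda=S_\lambda-S_{\lambda/2}$ for $\lambda\ge2$. In the latter case the symbol is supported in $\{\lambda/2\le[\eta,\xi]\le2\lambda\}$, and
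\begin{equation}\label{eq:LPkernel}
P_\lambda h=\int_{\R^6}k_\lambda(y)\,h^y\dd y,\qquad\int k_\lambda\dd y=0,\qquad\int|k_\lambda(y)|\,|y|^\alpha\langle y\rangle^q\dd y\lesssim\lambda^{-\alpha}.
\end{equation}
Any multiplier with symbol $\Phi(\eta/\lambda^a,\xi/\lambda)$, $\Phi\in C_c^\infty$, is a convolution with a rescaled Schwartz function. It is therefore bounded on the weighted spaces below, uniformly in $\lambda$. For the same reason, and by interpolation, passing from $L^2_N$ to $H^k_N$ costs a factor $\lambda^k$ on functions with frequencies $[\eta,\xi]\lesssim\lambda$.

On a time interval $(\tau,T)$ we write $L^pX$ for $L^p((\tau,T)\times\T^3;X)$. By \eqref{eq:weighted} and \eqref{eq:LPkernel},
\begin{equation}\label{eq:LPinfty}
\norm{P_\lambda f}_{L^\infty L^2_N}\lesssim\lambda^{-\alpha}\qquad\text{for all }N .
\end{equation}
We say that $f$ \emph{has regularity $m$} if, for all $\tau>\tau_0$ and all $N$,
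\begin{equation}\label{eq:LP2}
\norm{P_\lambda f}_{L^2L^2_N}\lesssim\lambda^{-m}.
\end{equation}
In this section constants may depend on $\tau,T,N,m$ and on \eqref{eq:weighted}, but not on $\lambda$.

\begin{lemma}[Equation for a block]\label{lem:block}
Let $f$ be as in Theorem \ref{thm:bootstrap}, with regularity $m>0$. For $\lambda\ge16$, the function $u=P_\lambda f$ solves
\[
\mathcal Tu=Q(f,u)+G_1+G_2,
\]
where the Fourier transform of $G_1$ is supported in $\{|\xi|\ge\lambda/2\}$, and
\[
\norm{Q(f,u)}_{L^2L^2}\lesssim\lambda^{2s-m},\qquad\norm{G_1}_{L^2L^2}\lesssim\lambda^{2s-m-\varepsilon},\qquad\norm{G_2}_{L^2L^2}\lesssim\lambda^{2s-m-2\varepsilon}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:Q1}. We set $G_1=[\mathcal T,P_\lambda]f$ and $G_2=P_\lambda Q(f,f)-Q(f,u)$. Let $\tilde f=(S_{4\lambda}-S_{\lambda/8})f$. Its Fourier transform agrees with that of $f$ on $\{\lambda/4\le[\eta,\xi]\le4\lambda\}$, and $\norm{\tilde f}_{L^2L^2_N}\lesssim\lambda^{-m}$.

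\textit{Step 1: Transport.}
In Fourier variables, $\mathcal T=\partial_t-\eta\cdot\nabla_\xi$. So $[\mathcal T,P_\lambda]$ is a multiplier, whose symbol is $-\eta\cdot\nabla_\xi$ applied to the symbol of $P_\lambda$. It is bounded by $C\lambda^{a-1}=C\lambda^{2s-\varepsilon}$, and it is supported in $\{|\xi|\ge\lambda/2,\ [\eta,\xi]\le2\lambda\}$. Thus $G_1=[\mathcal T,P_\lambda]\tilde f$ has the stated properties.

\textit{Step 2: Collisions.}
Let $f^\flat=S_{\lambda/16}f$ and $f^\sharp=f-f^\flat$. The operator $Q$ commutes with simultaneous translations, $Q(g,h)^y=Q(g^y,h^y)$. Consequently, the Fourier support of $Q(g,h)$ is contained in the sum of those of $g$ and $h$. The frequencies of $f^\flat$ satisfy $[\eta,\xi]\le\lambda/8$, so $P_\lambda Q(f^\flat,f)=P_\lambda Q(f^\flat,\tilde f)$. Since also $u=P_\lambda\tilde f$, we obtain
\begin{align*}
G_2={}&\int k_\lambda(y)\,Q\big((f^\flat)^y-f^\flat,\tilde f^y\big)\dd y-Q(f^\sharp,u)\\
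&+P_\lambda Q(f^\sharp,S_\lambda f)+P_\lambda Q(f^\sharp,f-S_\lambda f)=:I_1+I_2+I_3+I_4 .
\end{align*}
By \eqref{eq:weighted}, we have $\norm{(f^\flat)^y-f^\flat}_{L^\infty L^2_N}\lesssim|y|^\alpha\langle y\rangle^{N+2}$. Moreover, $\norm{\tilde f^y}_{L^2H^{2s}_N}\lesssim\langle y\rangle^N\lambda^{2s-m}$. So \eqref{eq:Q1} and \eqref{eq:LPkernel} give $\norm{I_1}_{L^2L^2}\lesssim\lambda^{2s-m-\alpha}$.

For the other terms we sum \eqref{eq:LPinfty} and \eqref{eq:LP2} over dyadic frequencies, using $m>0$ and $0<\alpha<2s$. We apply \eqref{eq:Q1} to $I_2$ and $I_3$, and \eqref{eq:Q2} to $I_4$:
\begin{align*}
\norm{I_2}_{L^2L^2}&\lesssim\norm{f^\sharp}_{L^\infty L^2_N}\norm u_{L^2H^{2s}_N}\lesssim\lambda^{-\alpha}\lambda^{2s-m},\\
\norm{I_3}_{L^2L^2}&\lesssim\norm{f^\sharp}_{L^2L^2_N}\norm{S_\lambda f}_{L^\infty H^{2s}_N}\lesssim\lambda^{-m}\lambda^{2s-\alpha},\\
\norm{I_4}_{L^2L^2}&\lesssim\lambda^{2s}\norm{f^\sharp}_{L^2L^2_N}\norm{f-S_\lambda f}_{L^\infty L^2_N}\lesssim\lambda^{2s}\lambda^{-m}\lambda^{-\alpha}.
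\end{align*}
As $\alpha=2\varepsilon$, the lemma follows.
\end{proof}

\subsection{Gain of regularity}

\begin{proposition}\label{prop:gain}
Let $f$ be as in Theorem \ref{thm:bootstrap}. If $f$ has regularity $m>0$, then it has regularity $m+\kappa/2$.
\end{proposition}

\begin{proof}
Fix $\tau_0<\tau<\tau'<T$. Let $\zeta(t)$ be smooth, equal to $0$ for $t\le\tau$ and to $1$ for $t\ge\tau'$. For $\lambda\ge16$ let $u=P_\lambda f$ and $w=\zeta u$, extended by zero to $t<\tau$. By Lemma \ref{lem:block},
\begin{equation}\label{eq:w}
\mathcal Tw=F:=Q(f,w)+\zeta G_1+\zeta G_2+\zeta'u,\qquad\norm F_{L^2L^2}\lesssim\lambda^{2s-m}.
\end{equation}
The function $w$ is smooth in $x$ and Schwartz in $v$, uniformly in $t$. By \eqref{eq:w}, also $\partial_tw\in L^2L^2$.

\textit{Step 1: Energy estimate.}
Set $W=\norm w_{L^2H^s}$. We test \eqref{eq:w} with $w$, and use \eqref{eq:dirichlet}, \eqref{eq:coer} and $\mathcal S_f\lesssim\vv$. The boundary term at the final time has a good sign. By its Fourier support, $G_1$ contributes at most $C\lambda^{-s}\norm{G_1}_{L^2L^2}W$. Thus
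\[
\norm w^2_{L^2H^s_{-1}}\lesssim\lambda^{-2m}+\lambda^{s-m-\varepsilon}\,W+\lambda^{2s-2m-2\varepsilon}.
\]
To remove the weight, let $\delta=\kappa/6$ and $R=\lambda^\delta$. Then
\begin{align*}
W&\le\norm{\phi_Rw}_{L^2H^s}+\norm{(1-\phi_R)w}_{L^2H^1}\\
&\lesssim R\,\norm w_{L^2H^s_{-1}}+R^{-1/\delta}\norm w_{L^2H^1_{1/\delta}}\lesssim\lambda^\delta\norm w_{L^2H^s_{-1}}+\lambda^{-m}.
\end{align*}
Since $\varepsilon\le s$, these two estimates and Young's inequality yield
\begin{equation}\label{eq:W}
W\lesssim\lambda^{s-m-\varepsilon+2\delta}.
\end{equation}

\textit{Step 2: Transfer of regularity.}
Let $0<\rho\le\lambda/2$. We claim that
\begin{equation}\label{eq:transfer}
\norm w_{L^2L^2}\lesssim\rho^{-s}\,W+\rho\,\lambda^{-a}\norm F_{L^2L^2}.
\end{equation}
The frequencies $|\xi|\ge\rho$ contribute at most $\rho^{-s}W$. On the part of the support of $\hat w$ where $|\xi|<\rho$, we have $|\eta|\ge(\lambda/2)^a$. For such $\eta$ set $t_\eta=2\rho/|\eta|$. Integration along characteristics gives
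\[
\hat w(t,\eta,\xi)=\hat w(t-t_\eta,\eta,\xi+t_\eta\eta)+\int_0^{t_\eta}\hat F(t-t',\eta,\xi+t'\eta)\dd t' .
\]
If $|\xi|<\rho$, then $|\xi+t_\eta\eta|\ge\rho$. Hence, in the norm of $L^2((-\infty,T)\times\R^3_\xi)$,
\[
\norm{\chi_{|\xi|<\rho}\,\hat w}\le\norm{\chi_{|\xi|\ge\rho}\,\hat w}+t_\eta\norm{\hat F}.
\]
We square and sum over $\eta$ to obtain \eqref{eq:transfer}.

\textit{Step 3: Conclusion.}
We choose $\rho=\frac12\lambda^{1-\vartheta}$ with $\vartheta=\frac{2\varepsilon}{1+s}$, so that $\varepsilon-s\vartheta=\vartheta-\varepsilon=\kappa$. Then \eqref{eq:w}, \eqref{eq:W} and \eqref{eq:transfer} give
\[
\norm w_{L^2L^2}\lesssim\lambda^{-m-\kappa+2\delta}+\lambda^{-m-\kappa}\lesssim\lambda^{-m-\frac{2\kappa}3}.
\]
Finally, by H\"older's inequality and \eqref{eq:LP2},
\[
\norm w_{L^2L^2_N}\le\norm w_{L^2L^2}^{3/4}\norm w_{L^2L^2_{4N}}^{1/4}\lesssim\lambda^{-m-\frac\kappa2}.
\]
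Since $w=P_\lambda f$ for $t\ge\tau'$, and $\tau'>\tau_0$ is arbitrary, this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bootstrap}]
By \eqref{eq:LPinfty}, $f$ has regularity $\alpha$. As $\kappa$ does not depend on $m$, Proposition \ref{prop:gain} shows that $f$ has regularity $m$ for every $m$. By Lemma \ref{lem:block}, $\norm{\partial_tP_\lambda f}_{L^2L^2}$ then decays faster than any power of $\lambda$ as well. Hence so does $\sup_{[\tau,T)}\norm{P_\lambda f(t)}_{L^2(\T^3\times\R^3)}$, and by interpolation with \eqref{eq:LPinfty} we may insert any polynomial weight.

Thus all derivatives of $f$ in $(x,v)$ are bounded with all weights, uniformly on $[\tau,T)$. By translation invariance $Q$ obeys the Leibniz rule in $(x,v)$, so \eqref{eq:Q1} shows that it maps this class of functions to itself. The bounds on the time derivatives now follow from the equation by induction.
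\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\tau\in(0,T)$. By Proposition \ref{prop:bounded}, $f$ is a distributional solution. By Lemma \ref{lem:decay}, it satisfies \eqref{eq:weighted} with $\tau_0=\tau/2$. Theorem \ref{thm:bootstrap} gives \eqref{eq:main}, and all constants along the way depend only on the stated quantities. In particular $f$ is a smooth, rapidly decaying solution on $(0,T)$. For such a solution \eqref{eq:renorm} is an equality by the chain rule, so the defect measures vanish. \qed

\end{document}
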